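\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\title{Embedded Balls in Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\qed{\hfill $\Box$ \bigskip}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\Vol{\mathrm{Vol}}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a universal constant $C$ such that every closed Riemannian manifold $M$ of dimension $n$ with sectional curvature $-1\le K<0$ contains an embedded ball of radius $n^{-C}$. In particular,
$$
\Vol(M)\ge n^{-(C+1/2)n}.
$$
Thus the Margulis--Heintze theorem holds with a radius which is polynomial, rather than exponential, in the dimension.
\end{abstract}

\section{Introduction}
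This paper is about the dependence on the dimension in the Margulis--Heintze theorem. That theorem says that a closed $n$-manifold with sectional curvature $-1\le K<0$ contains an embedded ball whose radius depends only on $n$, so that its volume is bounded from below (see \cite{G,BGS}). Buser and Karcher \cite{BK} obtained the radius $4^{-(n+3)}$. Locally symmetric manifolds have been studied separately: by Martin \cite{Mar}, Friedland and Hersonsky \cite{FH} and Kellerhals \cite{K} in the real hyperbolic case, by Xie, Wang and Jiang \cite{XWJ} in the complex case, and by Philippe \cite{P} in the quaternionic case. All of these radii are exponentially small in $n$. The loss comes from Dirichlet's principle, which is used to find a power of a short loop whose holonomy is close to the identity. Whether the exponential decay is real has remained unclear; see \cite[Introduction]{P} and \cite[Section 5]{B}. A much better bound, independent of $n$, was found by Gendulphe \cite{Ge} for non-compact real hyperbolic manifolds, by an argument which needs a cusp.

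Our first result shows that the decay is at worst polynomial.

\begin{theorem}\label{main}
There is a universal constant $C$ such that every closed Riemannian manifold of dimension $n\ge2$ with $-1\le K<0$ has a point at which the injectivity radius is at least $n^{-C}$.
\end{theorem}

\begin{remark}
Comparison with a Euclidean ball gives $\Vol(M)\ge n^{-(C+1/2)n}$. The radii quoted above give only $e^{-O(n^2)}$. For hyperbolic manifolds of even dimension the Gauss--Bonnet formula gives $\Vol(M)\ge\frac12\Vol(S^n)=n^{-(1/2+o(1))n}$, but no bound of the form $n^{-O(n)}$ was available for closed hyperbolic manifolds of odd dimension (see \cite[Section 6]{BB}).
\end{remark}

Our second result says where the embedded balls are. A group is called \emph{CSA} if the centralizer $T$ of every non-trivial element is abelian and satisfies $T\cap\gamma T\gamma^{-1}=\{1\}$ for all $\gamma\notin T$. The fundamental group of a closed negatively curved manifold is non-abelian and CSA, since $T$ is then the infinite cyclic stabilizer of an axis.

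\begin{theorem}\label{local}
There are universal constants $c,C>0$ with the following property. Let $M$ be a complete manifold of dimension $n\ge2$ with $-1\le K\le0$ whose fundamental group is CSA. Suppose that the loops of length at most $c$ based at some point generate a non-abelian group. Then there is a ball around this point, of radius at most $1/n$, such that the injectivity radius is at least $n^{-C}$ on at least nine tenths of its volume.
\end{theorem}

Section 2 reduces both theorems to a statement about points at which no short loop has small holonomy. This reduction is the classical commutator argument of \cite{BK,BGS}. The other two sections replace Dirichlet's principle. Suppose that a typical point carries a very short loop $g$, with centralizer $T$. In Section 3 we show that \emph{every} nearby point carries a very short conjugate of $g$; the tool is a shortcut inequality of the kind used by Mather \cite{Mat}. In Section 4 we use this to bound the total number of short loops from above, in terms of $T$ alone. We also bound it from below, by counting only the conjugates of $T$. The lower bound combines Frobenius' way of counting the conjugates of a malnormal subgroup with the unfolding used in Selberg's trace formula. The two bounds are compatible only if the number of short elements of $T$ is raised to a fixed power larger than one whenever the scale is multiplied by four. This cannot go on for more than $O(\log n)$ steps.

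We end the introduction with some notation. Write $M=\Gamma\backslash X$, where $X$ is the universal cover. The group $\Gamma$ is torsion-free, and we always assume that it is CSA. The image of $y\in X$ in $M$ is denoted by $\bar y$. We put $d_\gamma(y)=d(y,\gamma y)$, so that the injectivity radius at $\bar y$ is $\frac12\min_{\gamma\ne1}d_\gamma(y)$. The inverse of $\exp_x$ is denoted by $\log_x$, and $P_{xy}:T_yX\to T_xX$ is parallel transport along the geodesic. The translational and rotational parts of $\gamma$ at $x$ are
$$
b_\gamma=\log_x(\gamma x),\qquad A_\gamma=P_{x,\gamma x}\circ d\gamma\in O(T_xX),
$$
and we set $\|\gamma\|_x=\max\{d_\gamma(x),\|A_\gamma-I\|\}$. Matrix norms are operator norms unless stated otherwise. All constants implicit in $O(\cdot)$ are universal; in particular they do not depend on $n$.

Besides volume comparison, we use the following standard Jacobi field estimates \cite[Section 2.3 and Chapter 6]{BK}. If $a=d(x,y)\le1$ and $b=d(y,z)\le1$, then
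\begin{equation}\label{jacobi}
\begin{split}
\|P_{xy}P_{yz}-P_{xz}\|&=O(ab),\\
|\log_xz-\log_xy-P_{xy}\log_yz|&=O(ab(a+b)).
\end{split}
\end{equation}

\section{Loops with small holonomy commute}
Applying (\ref{jacobi}) to the points $x,\gamma x,\gamma\delta x$, we see that if $d_\gamma(x),d_\delta(x)\le1$ then
\begin{equation}\label{hom}
|b_{\gamma\delta}-b_\gamma-A_\gamma b_\delta|+\|A_{\gamma\delta}-A_\gamma A_\delta\|=O(d_\gamma(x)d_\delta(x)).
\end{equation}
It also follows from (\ref{jacobi}) that if $d(x,y),d_\gamma(x)\le t\le1/10$, then the rotational parts of $\gamma$ at $x$ and at $y$ differ, after parallel transport, by $O(t^2)$.

\begin{lemma}\label{commute}
There is a universal constant $c>0$ such that if $\|a\|_x<c$ for some $a\in\Gamma\setminus\{1\}$, then the elements $\gamma\in\Gamma$ with $d_\gamma(x)\le c$ commute with each other.
\end{lemma}
\textbf{Proof:}
Let $\gamma,\delta$ have small norm, and put $\kappa=(\delta\gamma)^{-1}\gamma\delta$. By (\ref{hom}), both $|b_{\gamma\delta}-b_{\delta\gamma}|$ and $\|A_{\gamma\delta}-A_{\delta\gamma}\|$ are $O(\|\gamma\|_x\|\delta\|_x)$. The first estimate bounds $d_\kappa(x)=d(\delta\gamma x,\gamma\delta x)$. The second, together with (\ref{hom}) for the product $(\delta\gamma)\kappa$, bounds $\|A_\kappa-I\|$. Hence $\|\kappa\|_x=O(\|\gamma\|_x\|\delta\|_x)$.

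Take $a\neq1$ of minimal norm, and let $T$ be its centralizer. If $c$ is small enough, the commutator of $a$ with any element of norm at most $4c$ has norm smaller than $\|a\|_x$, so every such element lies in $T$. If $d_\gamma(x)\le c$, then $\|\gamma^{-1}a\gamma\|_x=\|a\|_{\gamma x}\le4c$. So $\gamma^{-1}a\gamma\in T\cap\gamma^{-1}T\gamma$, and therefore $\gamma\in T$. \qed

We keep this constant $c$ from now on. Let $C_0$ be a large universal integer, and put
$$
N=n^{C_0},\qquad R=N^{-40},\qquad \rho=R/N,\qquad L=R/N^2 .
$$
The constants in $O(\cdot)$ will not depend on $C_0$. We use without comment that $N$ exceeds any fixed multiple of any fixed power of $n$.

\begin{proposition}\label{key}
Let $o\in X$ satisfy $\|\gamma\|_o\ge c$ for all $\gamma\ne1$. Then the injectivity radius is at least $R^2/2$ on at least nine tenths of the volume of $B_M(\bar o,L)$.
\end{proposition}

The proposition is proved in Sections 3 and 4. We first deduce the theorems from it.

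\medskip\noindent
\textbf{Proof of Theorem \ref{local}:}
By Lemma \ref{commute}, a lift $o$ of the given point satisfies the assumption of Proposition \ref{key}. \qed

\noindent
\textbf{Proof of Theorem \ref{main}:}
We are done if Theorem \ref{local} applies at some point, or if the injectivity radius is at least $c/2$ at some point. Suppose that neither happens. Then for each $y\in X$ the elements $\gamma\ne1$ with $d_\gamma(y)<c$ form a non-empty commuting set, so they have a common centralizer $T(y)$. The map $y\mapsto T(y)$ is locally constant, hence constant. Since $T(\gamma y)=\gamma T(y)\gamma^{-1}$, the subgroup $T(y)$ is normal. The CSA property now gives $\Gamma=T(y)$, which is absurd because $\Gamma$ is not abelian. \qed

\section{A short loop at a typical point is seen at all nearby points}
Let $o$ be as in Proposition \ref{key}, and put $B=B_M(\bar o,L)$ and $\varepsilon=N^{-3}$. For $w,z\in M$, say that $z$ is \emph{$w$-interior} if $z=\sigma(1-\varepsilon)$ for some minimizing geodesic $\sigma:[0,1]\to M$ with $\sigma(0)=w$. Call a point of $B$ \emph{typical} if it is $z$-interior for more than half of the points $z\in B$. Proportions always refer to volume.

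\begin{lemma}\label{typical}
If $d(w,\bar o)\le3R$, then at least $99/100$ of $B$ is $w$-interior. Consequently, at least $9/10$ of $B$ is typical.
\end{lemma}
\textbf{Proof:}
Consider the map $\sigma(1)\mapsto\sigma(1-\varepsilon)$, where $\sigma$ runs over the minimizing geodesics starting at $w$. It is defined and injective off the cut locus of $w$. Since $K\ge-1$, its Jacobian at distance $t\le1$ from $w$ is at least
$$
(1-\varepsilon)\left(\frac{\sinh((1-\varepsilon)t)}{\sinh t}\right)^{n-1}\ge(1-\varepsilon)^{2n}.
$$
It maps the ball $B_M(\bar o,L-4\varepsilon R)$ into $B$. By the Bishop--Gromov inequality this ball has volume at least $(1-4/N)^{2n}\Vol(B)$. This proves the first claim. The second follows from Fubini's theorem and Markov's inequality. \qed

Fix $x\in X$ with $d(x,o)\le L$ such that $\bar x$ is typical. To prove Proposition \ref{key} it suffices to show that no $g\ne1$ satisfies
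\begin{equation}\label{short}
d_g(x)\le R^2 .
\end{equation}
From now on we assume that such an element $g$ exists.

Identify $X$ with $\RR^n=T_xX$ by $\log_x$, and take all translational and rotational parts at $x$. On the ball of radius $20R$ the Riemannian volume has density between $1$ and $2$. If $y,z$ lie in this ball and $d_\gamma(x)\le20R$, then (\ref{jacobi}) gives
\begin{equation}\label{chart}
d(y,z)=|y-z|+O(R^3),\qquad \gamma y=A_\gamma y+b_\gamma+O(R^3).
\end{equation}
It also shows that the geodesic from $y$ to $z$ is $t\mapsto(1-t)y+tz+O(R^3)$. Define
$$
\Theta=\{y\in X:\ d_g(y)\le RN^{-19}\}.
$$

\begin{lemma}\label{onto}
Every $w\in M$ with $d(w,\bar x)\le2R$ has a lift $\tilde w\in\Theta$ such that $d(x,\tilde w)\le d(\bar x,w)+4L$.
\end{lemma}
\textbf{Proof:}
Let $\sigma:[0,1]\to B(x,3R)$ be a geodesic whose projection to $M$ is minimizing. We claim that
\begin{equation}\label{shortcut}
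d_g(\sigma(0))\le\varepsilon^{-1}\big(d_g(\sigma(1-\varepsilon))+O(R^2)\big).
\end{equation}
Put $y=\sigma(0)$ and $z=\sigma(1)$. Let $y',z'$ be their images under the Euclidean isometry $u\mapsto A_gu+b_g$. By minimality, $d(gy,z)$ and $d(y,gz)$ are both at least $d(y,z)$. Hence, by (\ref{chart}),
$$
2\langle y'-y,z'-z\rangle=|y'-z|^2+|y-z'|^2-2|y-z|^2\ge-O(R^4).
$$
It follows that
$$
|\varepsilon(y'-y)+(1-\varepsilon)(z'-z)|^2\ge\varepsilon^2|y'-y|^2-O(R^4).
$$
The vector on the left has length $d_g(\sigma(1-\varepsilon))+O(R^3)$, which gives (\ref{shortcut}).

Now let $w$ be given. By Lemma \ref{typical} there is $z\in B$ such that $\bar x$ is $z$-interior and $z$ is $w$-interior. Lift the first of the two corresponding geodesics so that it passes through $x$ at time $1-\varepsilon$. Its initial point $\tilde z$ satisfies $d(x,\tilde z)\le2L$, and $d_g(\tilde z)=O(N^3R^2)$ by (\ref{short}) and (\ref{shortcut}). Lift the second geodesic so that it passes through $\tilde z$ at time $1-\varepsilon$. Its initial point $\tilde w$ satisfies $d(\tilde z,\tilde w)=d(z,w)\le d(\bar x,w)+2L$. By (\ref{shortcut}) again, $d_g(\tilde w)=O(N^6R^2)\le RN^{-19}$. \qed

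\section{A typical point has no short loop}
We now derive a contradiction from (\ref{short}). Let $T$ be the centralizer of $g$, and put
$$
\Gamma_0=\{\gamma\in\Gamma:\ d_\gamma(x)\le10R\},\qquad T_0=T\cap\Gamma_0 .
$$
If $\gamma,\delta\in\Gamma_0$ are distinct, then $\gamma^{-1}\delta$ moves $o$ by less than $c$, so its rotational part at $o$ is at distance at least $c$ from $I$. Changing the base point to $x$ and using (\ref{hom}), we get
\begin{equation}\label{sep}
\|A_\gamma-A_\delta\|\ge c/2,\qquad\mbox{and hence}\qquad|\Gamma_0|\le e^{O(n^2)} .
\end{equation}

The proof has three steps. First we put $T_0$ in diagonal form. Then we count short loops in two ways. Finally we compare the two counts.

The first step rests on a lemma about almost commuting matrices. Its proof uses the familiar device of splitting along spectral gaps (compare \cite{PS}). What matters for us is that the bound does not depend on the number of matrices.

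\begin{lemma}\label{diag}
Let $\mathcal A\subset O(n)$ be a finite set with $\|AA'-A'A\|\le\delta$ for all $A,A'\in\mathcal A$. Then there is an orthogonal decomposition $\RR^n=\bigoplus_jE_j$, with each $E_j$ identified isometrically with $\RR$ or $\CC$, such that every $A\in\mathcal A$ is within $O(n^2\delta^{1/4})$ of a map which acts on each $E_j$ as multiplication by a scalar of modulus one.
\end{lemma}
\textbf{Proof:}
Let $\mathcal U$ consist of all products of one or two matrices from $\mathcal A$ and their transposes. Commutators of elements of $\mathcal U$ have Hilbert--Schmidt norm at most $\delta'=4\sqrt n\,\delta$. Put $\eta=3n^2\sqrt{\delta'}$. We may assume that $\eta\le1$, since otherwise there is nothing to prove.

Starting from the trivial decomposition, we split $\RR^n$ step by step. After $i$ steps, the off-diagonal part of each $U\in\mathcal U$ will have Hilbert--Schmidt norm at most $i\sqrt{\delta'}/n\le\sqrt{\delta'}$. For a summand $E$, the diagonal blocks then satisfy $(UU')_E=U_EU'_E$ up to an error $\delta'$ in that norm, so their commutators are at most $3\delta'$. Suppose that the symmetric part $H$ of some $U_E$ has two consecutive eigenvalues differing by at least $3n\sqrt{\delta'}$. Split $E$ at this gap. Since $\|HU'_E-U'_EH\|_{HS}\le3\delta'$, the new off-diagonal entries of any $U'\in\mathcal U$ have Hilbert--Schmidt norm at most $\sqrt{\delta'}/n$, as required. The process stops after fewer than $n$ steps. At the end, the symmetric part of every $U_E$ is within $\eta$ of a scalar.

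Fix a final summand $E$. For $A\in\mathcal A$ let $Y_A$ be the skew-symmetric part of $A_E$, so that $A_E-Y_A$ is within $\eta$ of a scalar. The matrices $Y_A$ commute up to $O(\delta')$. Looking at the symmetric part of $(AA')_E$, we see that $Y_AY_{A'}$ is within $O(\eta)$ of a scalar. Let $\kappa=\|Y_{A_0}\|$ be the largest of the norms $\|Y_A\|$. If $\kappa$ is at most a large constant times $\sqrt\eta$, split $E$ into lines arbitrarily. Otherwise $Y_{A_0}^2=-\kappa^2I+O(\eta)$, so $Y_{A_0}=\kappa\mathcal J+O(\eta/\kappa)$, where the polar factor $\mathcal J$ is an orthogonal complex structure on $E$. Then $\kappa Y_A\mathcal J$ is within $O(\eta)$ of a scalar, so $Y_A$ is within $O(\sqrt\eta)$ of a real multiple of $\mathcal J$. Split $E$ into $\mathcal J$-invariant planes.

In this way each $A$ is within $O(\sqrt\eta)=O(n^2\delta^{1/4})$ of a map acting by scalars. As $A$ is orthogonal, normalizing the scalars at most doubles the error. \qed

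By (\ref{hom}), the lemma applies to $\{A_\tau:\tau\in T_0\}$ with $\delta=O(R^2)$. We obtain maps $\Lambda_\tau=\bigoplus_j\lambda_j(\tau)$ with $|\lambda_j(\tau)|=1$ and $\|A_\tau-\Lambda_\tau\|\le N^{-19}$. Thus
\begin{equation}\label{model}
\tau y=\Lambda_\tau y+b_\tau+O(RN^{-19})\qquad(\tau\in T_0,\ |y|\le10R).
\end{equation}
The identity $\sigma\tau x=\tau\sigma x$ then gives
\begin{equation}\label{comm}
(\Lambda_\sigma-I)b_\tau=(\Lambda_\tau-I)b_\sigma+O(RN^{-19})\qquad(\sigma,\tau\in T_0).
\end{equation}
Define
$$
J=\{j:\ |\lambda_j(g)-1|\ge N^{-6}\},\qquad V=\bigoplus_{j\in J}E_j,\qquad F=V^\perp .
$$
By (\ref{sep}), $J$ is not empty. Write $y_V$ for the projection of $y$ to $V$. Taking $\sigma=g$ in (\ref{comm}) and $\tau=g$ in (\ref{model}), we find that
\begin{equation}\label{thin}
|y_V|=O(RN^{-13})\quad\mbox{if $y=b_\tau$ with $\tau\in T_0$, or if $y\in\Theta$ and $|y|\le10R$.}
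\end{equation}

Tile $F$ by cubes of side $\rho/n$, with edges parallel to an orthonormal basis adapted to the $E_j$. Let $F_0$ be the union of the cubes which meet the ball of radius $R$. For $u\in F_0$ and $RN^{-4}\le r\le RN^{-3}$, set
$$
p_r(u)=\sum_{\tau\in T_0}e^{-d_\tau(u)^2/r^2}.
$$
Every $\tau\in T$ with $d_\tau(u)\le4L$ lies in $T_0$. Since $L\ge Nr$, the terms with $d_\tau(u)>L/4$ contribute at most $1$ in total, by (\ref{sep}). By (\ref{model}) we have $d_g(u)\le2RN^{-6}$. The elements $g^i$ with $|i|\le N$ are distinct and move $u$ by at most $2r/N$, so
\begin{equation}\label{pbounds}
N\le p_r(u)\le e^{O(n^2)} .
\end{equation}
Next, put $s=1-N^{-1/2}$ and
$$
D(\tau)=\prod_{j\in J}|1-s\lambda_j(\tau)|^{\dim E_j},\qquad
q_r(u)=\sum_{\substack{\tau\in T\setminus\{1\}\\ d_\tau(u)\le L/2}}\frac{e^{-d_\tau(u)^2/r^2}}{D(\tau)} .
$$

We also need a slowly varying weight which unfolds integrals over $T\backslash X$. Define
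$$
W(y)=e^{-d(y,Tx)/\rho},\qquad
\omega(y)=W(y)\,\frac{e^{-d(x,y)/\rho}}{\sum_{\tau\in T}e^{-d(\tau x,y)/\rho}} .
$$
Volume comparison gives
\begin{equation}\label{expint}
\int_Xe^{-d(x,y)/(2\rho)}\,dy\le e^{O(n^2)}\rho^n .
\end{equation}
The balls $B(\tau x,\rho)$ have volume at least $e^{-O(n^2)}\rho^n$ and cover each point at most $|\Gamma_0|$ times. So (\ref{expint}) shows that the series above converges and that $\omega(x)\ge e^{-O(n^2)}$. Moreover, $\log\omega$ is $(3/\rho)$-Lipschitz, $\omega(y)\le e^{-d(x,y)/\rho}$, and $\sum_{\tau\in T}\omega(\tau y)=W(y)$.

Let $\mu$ be the probability measure on $F_0$ whose density with respect to Lebesgue measure on $F$ is proportional to $\omega$ (a point mass if $F=\{0\}$). It does not depend on $r$. Call $r$ \emph{admissible} if $2RN^{-4}\le r\le RN^{-3}/2$.

We come to the second step, which is the heart of the proof.

\begin{lemma}\label{count}
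For every admissible $r$,
$$
\int q_r\,d\mu=O\left(\int p_{2r}\,d\mu\right).
$$
\end{lemma}
\textbf{Proof:}
Let $k(y,z)=e^{-d(y,z)^2/r^2}$ if $d(y,z)\le L$, and $k(y,z)=0$ otherwise. The function $G(\bar y)=\sum_{\gamma\in\Gamma}k(y,\gamma y)$ is well defined on $M$. We estimate
$$
\mathcal I=\int_{B_M(\bar x,2R)}e^{-d(\bar x,w)/\rho}\,G(w)\,dw
$$
from both sides, in units of
$$
Z=(\pi r^2)^{m/2}\int_{F_0}\omega(u)\,du,\qquad m=\dim V .
$$
Note that $Z\ge e^{-O(n^2)}r^n$, and that $R^2N^{-13}\le r^2N^{-5}$.

\medskip\noindent
\emph{Upper bound.} Define the $T$-invariant function
$$
S(y)=\sup\Big\{\sum_{\tau\in T}k(\tau z,y):\ z\in\Theta,\ |z|\le3R\Big\}.
$$
If $\tau z$ and $\tau'z$ are both within $L$ of $y$, then $\tau^{-1}\tau'\in\Gamma_0$. Hence $S\le|\Gamma_0|$.

Given $w\in B_M(\bar x,2R)$, let $z=\tilde w$ be the lift from Lemma \ref{onto}. Then
$$
G(w)=\sum_{Th\in T\backslash\Gamma}\ \sum_{\tau\in T}k(\tau z,hz).
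$$
The inner sum is at most $S(hz)$. If it is non-zero, then $d(hz,Tx)\le d(\bar x,w)+5L$. Therefore
$$
e^{-d(\bar x,w)/\rho}G(w)\le2\sum_{Th\in T\backslash\Gamma}W(hz)S(hz).
$$
The last sum runs over the fiber of the covering $T\backslash X\to M$ above $w$. Integrating, we get
$$
\mathcal I\le2\int_{T\backslash X}WS=2\int_X\omega S .
$$
By (\ref{expint}), the region $|y|>R$ contributes at most $e^{O(n^2)}e^{-N/2}\rho^n$. This is less than $Z$, because $\rho/r\le N^3$.

Now let $|y|\le R$, and write $y=u+v$ with $u\in F_0$ and $v\in V$. Let $z\in\Theta$, and consider those $\tau\in T$ for which $k(\tau z,y)\ne0$. The set $\Theta$ is $T$-invariant, so (\ref{thin}) applies to $\tau z$ and gives
$$
d(\tau z,y)^2=d(\tau z,u)^2+|v|^2+O(R^2N^{-13}).
$$
In particular $|v|\le2L$ and $d(\tau z,u)\le2L$. Among these $\tau$, let $\tau_0$ minimize $d(\tau z,u)$. Then
$$
d_{\tau_0\tau^{-1}}(u)=d(\tau^{-1}u,\tau_0^{-1}u)\le2d(\tau z,u)\le4L .
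$$
Summing over $\tau$, we obtain $S(y)\le2e^{-|v|^2/r^2}p_{2r}(u)$. Also $\omega(y)\le2\omega(u)$ whenever $S(y)\neq0$. Integrating first in $v$ and then in $u$, we conclude that
\begin{equation}\label{upper}
\mathcal I=O\left(Z\int p_{2r}\,d\mu\right).
\end{equation}

\medskip\noindent
\emph{Lower bound.} By the CSA property, the elements $h^{-1}\tau h$, with $Th\in T\backslash\Gamma$ and $\tau\in T\setminus\{1\}$, are pairwise distinct. Keep only these terms of $G$. Since $d(\bar x,\bar y)\le d(y,Tx)$, unfolding gives
\begin{align*}
\mathcal I&\ge\int_{T\backslash\{y:\,d(y,Tx)<2R\}}W(y)\sum_{\tau\in T\setminus\{1\}}k(y,\tau y)\,dy\\
&\ge\int_{B(x,2R)}\omega(y)\sum_{\tau\in T\setminus\{1\}}k(y,\tau y)\,dy .
\end{align*}
Let $y=u+v$ with $u\in F_0$, $v\in V$ and $|v|\le L/5$, and let $\tau\in T$ satisfy $d_\tau(u)\le L/2$. Then $\omega(y)\ge\omega(u)/2$. By (\ref{model}) and (\ref{thin}),
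$$
d_\tau(y)^2=d_\tau(u)^2+|(I-\Lambda_\tau)v|^2+O(R^2N^{-13}),
$$
and in particular $d_\tau(y)\le L$. For $|\lambda|=1$ we have $|1-s\lambda|^2=(1-s)^2+s|1-\lambda|^2$. Hence
$$
k(y,\tau y)\ge\frac12\,e^{-d_\tau(u)^2/r^2}\exp\left(-\frac{|(I-s\Lambda_\tau)v|^2}{sr^2}\right).
$$
The last factor is a Gaussian on $V$ of total mass $(\pi sr^2)^{m/2}/D(\tau)$, and $s^{m/2}\ge1/2$. After normalization, its second moment is at most $nr^2/(1-s)^2\le nL^2/N$. So at least half of its mass lies in $\{|v|\le L/5\}$. It follows that
$$
\mathcal I\ge\frac Z{16}\int q_r\,d\mu .
$$
Together with (\ref{upper}), this proves the lemma. \qed

In the third step we show that $q_r$ is much larger than $p_{r/2}$. The next lemma does this when $J$ is large, and the one after it shows that $J$ is large enough.

\begin{lemma}\label{gain}
Let $r$ be admissible, $u\in F_0$ and $p=p_{r/2}(u)$. Then
$$
q_r(u)\ge\frac p{50}\,\min\{2^{|J|},p^{1/14}\}.
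$$
\end{lemma}
\textbf{Proof:}
Write $d_\tau$ for $d_\tau(u)$. Let $\ell$ be the largest integer such that $\ell\le|J|$ and $100^\ell\le\sqrt p$, and choose $J'\subset J$ with $|J'|=\ell$. Cut the unit circle into $100$ equal arcs. Sort the elements $\tau\in T$ with $d_\tau\le L/4$ into classes, according to the arcs which contain the numbers $\lambda_j(\tau)$, $j\in J'$. These elements carry at least half of $p$, so some class $\mathcal C$ satisfies
$$
a:=\sum_{\tau\in\mathcal C}e^{-4d_\tau^2/r^2}\ge\frac p{2\cdot100^\ell}\ge\frac{\sqrt N}2 .
$$
Let $\tau,\sigma$ be independent random elements of $\mathcal C$, each with law $e^{-4d_\tau^2/r^2}/a$. The probability that $\tau=\sigma$ is at most $1/a$. We have $d_{\tau\sigma^{-1}}\le L/2$ and $d_{\tau\sigma^{-1}}^2\le2d_\tau^2+2d_\sigma^2$. For fixed $\sigma$, keep in $q_r(u)$ only the terms $\tau\sigma^{-1}$, and then average over $\sigma$. This gives
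\begin{equation}\label{avg}
q_r(u)\ge a\,\EE\left[\mathbf 1_{\tau\ne\sigma}\,\frac{e^{2(d_\tau^2-d_\sigma^2)/r^2}}{D(\tau\sigma^{-1})}\right].
\end{equation}

Put $\zeta_j=\lambda_j(\tau)\overline{\lambda_j(\sigma)}$. By (\ref{hom}), $\lambda_j(\tau\sigma^{-1})=\zeta_j+O(N^{-19})$. As $|1-s\zeta_j|\ge N^{-1/2}$, replacing each $\lambda_j(\tau\sigma^{-1})$ by $\zeta_j$ changes $D$ by a factor of at most $2$. For $j\in J'$ we have $|1-s\zeta_j|^{\dim E_j}\le(7/100)^2$. Indeed, if $E_j$ is a plane then $|1-\zeta_j|\le2\pi/100$, and if it is a line then $\zeta_j=1$. Thus
$$
D(\tau\sigma^{-1})\le2\,(7/100)^{2\ell}e^Y,\qquad Y=\sum_{j\in J\setminus J'}\dim E_j\cdot\log|1-s\zeta_j| .
$$
By independence,
$$
\EE\log|1-s\zeta_j|=-\sum_{i\ge1}\frac{s^i}i\,\big|\EE\,\lambda_j(\tau)^i\big|^2\le0 .
$$
So $\EE Y\le0$. Since $Y\ge-n\log N$ always, it follows that
$$
\EE[Y\mid\tau\ne\sigma]\le\frac{n\log N}{a-1}\le1 .
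$$
By symmetry, $\EE[d_\tau^2-d_\sigma^2\mid\tau\ne\sigma]=0$. Applying Jensen's inequality in (\ref{avg}), conditionally on $\tau\ne\sigma$, we get
$$
q_r(u)\ge\frac a{4e}\left(\frac{100}7\right)^{2\ell}\ge\frac p{8e}\left(\frac{100}{49}\right)^{\ell}\ge\frac{2^\ell p}{25}.
$$
Finally, $2^\ell\ge\frac12\min\{2^{|J|},p^{1/14}\}$ by the choice of $\ell$. \qed

\begin{lemma}\label{moment}
There is a universal constant $C_1\ge2$ such that
$$
\int p_r^2\,d\mu\le C_1^{|J|}\qquad\mbox{for }RN^{-4}\le r\le RN^{-3}.
$$
\end{lemma}
\textbf{Proof:}
Put $c'=c/10$. Call an index $j\notin J$ \emph{active} if $|\lambda_j(\sigma)-1|>c'$ for some $\sigma\in T_0$. For each active $j$ fix such a $\sigma$, and let $z_j=(b_\sigma)_j/(1-\lambda_j(\sigma))$, where the subscript $j$ denotes the component in $E_j$. By (\ref{model}) and (\ref{comm}),
$$
(\tau u-u)_j=(\lambda_j(\tau)-1)(u_j-z_j)+O(RN^{-19})\qquad(\tau\in T_0,\ u\in F_0).
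$$
Let $J(u)$ be the set of active indices with $|u_j-z_j|<L/c'$. If $\tau\in T_0$ and $d_\tau(u)\le L/4$, then $|\lambda_j(\tau)-1|\le c'$ for every $j\notin J\cup J(u)$. By (\ref{sep}), two such elements coincide if their values $\lambda_j$ differ by at most $2c'$ for all $j\in J\cup J(u)$. Hence
$$
p_r(u)\le2\,C_2^{|J|+|J(u)|}
$$
with a universal constant $C_2$.

Let $u$ be uniformly distributed in one of the cubes forming $F_0$. The events $\{j\in J(u)\}$ are independent, and each has probability $O(nL/\rho)=O(n/N)$. So $\EE\,C_2^{2|J(u)|}\le(1+O(n/N))^n\le2$. On each cube $\omega$ varies by a bounded factor, and therefore $\int p_r^2\,d\mu=O(C_2^{2|J|})$. Since $|J|\ge1$, the lemma follows. \qed

\noindent
\textbf{Proof of Proposition \ref{key}:}
Write $\Pi(r)=\int p_r\,d\mu$, and put
$$
H=C_1^{|J|},\qquad\alpha=\min\left\{\frac1{14},\frac{\log2}{\log C_1}\right\}.
$$
The constant $\alpha$ is universal and does not depend on $C_0$. Let $r$ be admissible. By Lemma \ref{moment}, the set where $p_{r/2}>H$ contributes at most $1$ to $\Pi(r/2)$. Off this set, Lemma \ref{gain} gives $q_r\ge p_{r/2}^{1+\alpha}/50$. By Jensen's inequality and Lemma \ref{count},
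$$
\big(\Pi(r/2)-1\big)^{1+\alpha}\le50\int q_r\,d\mu=O(\Pi(2r)).
$$
Since $\Pi(r/2)\ge N$ by (\ref{pbounds}), for $C_0$ large this implies
$$
\Pi(2r)\ge\Pi(r/2)^{1+\alpha/2}.
$$
Start at the scale $RN^{-4}$ and apply this inequality $\lfloor\log_4N\rfloor$ times. We reach a scale $r\le RN^{-3}$ at which
$$
\log\Pi(r)\ge(1+\alpha/2)^{\lfloor\log_4N\rfloor}\log N\ge\tfrac14N^{\alpha/4}=\tfrac14n^{C_0\alpha/4}.
$$
But $\log\Pi(r)=O(n^2)$ by (\ref{pbounds}). This is a contradiction when $C_0$ is large enough.

Thus no $g\ne1$ satisfies (\ref{short}), and the injectivity radius is at least $R^2/2$ at every typical point of $B$. By Lemma \ref{typical}, these points make up at least nine tenths of $B$. \qed

We close with three remarks.

\begin{remark}
Compactness and strict negativity of the curvature were used only to know that $\Gamma$ is non-abelian and CSA. So Theorem \ref{main} holds for every complete manifold with $-1\le K\le0$ and such a fundamental group. This includes closed manifolds of dimension at least two with $-1\le K\le0$ whose fundamental group is Gromov hyperbolic.
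\end{remark}

\begin{remark}
Belolipetsky \cite[Section 5]{B} suggested that the Margulis constant of hyperbolic space has a polynomial lower bound. For closed manifolds, Theorem \ref{main} gives the embedded ball that such a bound would provide, and does so in variable curvature. We do not prove the bound on the Margulis constant itself: Theorem \ref{local} controls most points of a small ball, but not its center.
\end{remark}

\begin{remark}
The exponent $C$ given by the proof is large, and we have not tried to optimize it. We do not know whether the radius in Theorem \ref{main} can be taken independent of the dimension.
\end{remark}

\end{document}
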